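\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{t}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\comp}{(M,\omega,\Phi)}
\newcommand{\Dt}{\Delta_{\mathrm{tall}}}
\newcommand{\Ds}{\Delta_{\mathrm{short}}}

\title{Compact monotone complexity one $T$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

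\begin{document}

\begin{abstract}
We prove that every compact monotone complexity one $T$-space has an invariant compatible complex structure that makes it a Fano manifold. This removes the tallness hypothesis from a theorem of Charton, Sabatini and Sepe, and proves the conjecture of Fine and Panov for six-manifolds with a Hamiltonian action of a two-torus. We show that the painting of a monotone space is trivial, and that every compact complexity one $T$-space with trivial painting is K\"ahler. The second statement answers a question of Charton, Kessler and Tolman. For monotone spaces we deduce a complete set of invariants, a criterion for the action to extend to a toric one, and a finiteness theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fano manifolds, the compact complex manifolds with ample anticanonical bundle, form a small class: they are simply connected, and in each dimension they fall into finitely many deformation families \cite{kmm}. By Kodaira's embedding theorem, they are the compact complex manifolds whose first Chern class contains a K\"ahler form. This condition has a purely symplectic version. One calls $(M,\omega)$ {\bf monotone} if $c_1=\lambda[\omega]$ for some real $\lambda$, and {\bf positive monotone} if $\lambda>0$.

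A compact positive monotone manifold of dimension four is diffeomorphic to a Fano surface \cite{mcduff}, whereas from dimension twelve on it need not even be simply connected \cite{fp_hyp}. Fine and Panov conjectured that in dimension six it is diffeomorphic to a Fano threefold as soon as it carries a Hamiltonian circle action \cite[Conjecture 1.4]{fp}; see \cite{cho,lp} for progress.

More generally, let $T$ be a compact torus of positive dimension. A {\bf Hamiltonian $T$-space} $\comp$ is a connected symplectic manifold with an effective Hamiltonian $T$-action and a moment map $\Phi$. Its {\bf complexity} is $\frac12\dim M-\dim T$. We call it {\bf K\"ahler} if it has a $T$-invariant integrable complex structure compatible with $\omega$. A compact monotone Hamiltonian $T$-space is positive monotone \cite[Section 3.1]{css}, so it is Fano whenever it is K\"ahler. This leads to a strong form of \cite[Problem 1.1]{css}.

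\begin{problem}\label{prob}
Which compact monotone Hamiltonian $T$-spaces are K\"ahler?
\end{problem}

Every compact space of complexity zero is K\"ahler by Delzant \cite{delzant}, and so is every compact four-dimensional space of complexity one by Karshon \cite{karshon}. In dimension six, Tolman found a compact complexity one space that is not \cite{tolman}. Charton, Sabatini and Sepe \cite[Theorem 1.8]{css} proved that a compact monotone complexity one space is K\"ahler if it is {\bf tall}, meaning that none of its reduced spaces is a point. They rely on the classification of Karshon and Tolman \cite{kt1,kt2,kt3}, which is available only for tall spaces. All tall monotone spaces turn out to be toric, so basic examples such as the quadric threefold and the flag threefold are left out.

Less was known without tallness. Sabatini and Sepe \cite{ss} showed that compact monotone complexity one spaces are simply connected and have Todd genus one. Charton and Kessler \cite{ck} showed that the six-dimensional ones of GKM type are diffeomorphic to Fano threefolds. Finiteness results for monotone GKM$_3$ spaces are proved in \cite{ksz}.

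\subsection{The results}
Our main result solves Problem \ref{prob} in complexity one, in every dimension and with no further hypothesis.

\begin{theorem}\label{thm:Fano}
Every compact monotone complexity one $T$-space $\comp$ has a $T$-invariant integrable complex structure $J$ compatible with $\omega$. The manifold $(M,J)$ is Fano, and the action extends to an effective holomorphic action of the complex torus $T_\C$.
\end{theorem}

\begin{corollary}\label{cor:FP}
A compact connected monotone symplectic six-manifold with an effective Hamiltonian $T^2$-action is equivariantly symplectomorphic to a Fano threefold with an invariant K\"ahler form and a holomorphic $T^2$-action.
\end{corollary}

We deduce Theorem \ref{thm:Fano} from a criterion that does not involve monotonicity. The exceptional orbits in the two-dimensional reduced spaces form the {\bf skeleton}, and the {\bf painting} records how they move as the value of the moment map varies (see Section \ref{sec:painting}). Charton, Kessler and Tolman proved that a compact K\"ahler complexity one space has trivial painting, and conjectured the converse \cite[Theorem 1.1 and Question 1.5]{ckt}. The converse was known in dimension four, and for the simply connected tall spaces with two-colorable skeleton treated by Liu, Palmer and Tolman \cite{lpt}; see also \cite{liu}. We prove it in general.

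\begin{theorem}\label{thm:Kahler}
A compact complexity one $T$-space with trivial painting is K\"ahler. Hence, by \cite[Theorem 1.1]{ckt}, a compact complexity one $T$-space is K\"ahler if and only if its painting is trivial.
\end{theorem}

In the tall monotone case the Duistermaat--Heckman function is a complete invariant, the action always extends to a toric one, and there are finitely many spaces in each dimension \cite[Theorems 1.4 and 1.7, Corollary 1.6]{css}. Each of these statements is false without tallness (see Example \ref{exm}). The next three theorems replace them.

\begin{theorem}\label{thm:classification}
Two compact monotone complexity one $T$-spaces are isomorphic if and only if they have the same Duistermaat--Heckman function and isomorphic skeleta.
\end{theorem}

After rescaling $\omega$ and translating $\Phi$, a compact monotone space becomes {\bf normalized}: $[\omega]=2\pi c_1$, and the value of $\Phi$ at each fixed point is minus the sum of the isotropy weights \cite[Section 3.1]{css}.

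\begin{theorem}\label{thm:extension}
The action on a compact normalized monotone complexity one $T$-space extends to a symplectic toric $(T\times S^1)$-action if and only if $\Phi^{-1}(0)$ contains at most two exceptional orbits.
\end{theorem}

\begin{theorem}\label{thm:finite}
In each dimension, compact normalized monotone complexity one $T$-spaces have finitely many symplectomorphism types. Those whose action does not extend to a toric one form finitely many equivalence classes.
\end{theorem}

Our method needs the reduced spaces to be at most two-dimensional. It says nothing in complexity two or more, and the conjecture of Fine and Panov for general circle actions is not settled here.

\subsection{Structure of the paper}
Section \ref{sec:prelim} recalls the local theory and the invariants. In Section \ref{sec:straight} we replace each one-point reduced space by a sphere, which turns the orbit space into a smooth surface bundle over the moment polytope. A trivial painting then yields a map $f$ to a Riemann surface with controlled singularities. In Section \ref{sec:kahler} we build local complex structures for which $f$ is holomorphic, glue them by solving a Cousin problem, and obtain Theorem \ref{thm:Kahler}. The classification of tall spaces is not used. In Section \ref{sec:monotone} we show that the skeleton of a monotone space retracts radially onto its part over the origin, and we prove the remaining theorems.

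Several ingredients are borrowed. The defining monomial, and the idea of choosing special charts near exceptional orbits, are due to Karshon and Tolman \cite{kt1,kt2}. The deformation by which we gain positivity in Section \ref{sec:kahler} is the imaginary time flow of $|\Phi|^2$, studied in \cite{bfmn,lw}. The description of invariant divisors in Section \ref{sec:invariants} is the standard one from \cite{timashev,ah}.

\subsection{Conventions}
\subsubsection*{Hamiltonian spaces}
Throughout, $\comp$ is a compact complexity one $T$-space of dimension $2n\ge4$. The kernel of $\exp\colon\g\to T$ is $2\pi\ell$, a weight $\eta\in\ell^*$ acts by $e^{i\langle\eta,\xi\rangle}$, and $\iota_{\xi^\#}\omega=-d\langle\Phi,\xi\rangle$. We fix an inner product on $\g$. An {\bf isomorphism} is a symplectomorphism that intertwines the moment maps. An {\bf equivalence} is one that does so up to an element of $\mathrm{GL}(\ell^*)\ltimes\g^*$.

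The image $\Delta=\Phi(M)$ is a convex polytope, and $\Phi\colon M\to\Delta$ is open with connected fibers (see \cite{sjamaar}). The Duistermaat--Heckman function is the continuous density on $\Delta$ of the push-forward of the Liouville measure \cite[Section 2.2]{css}. By Moser's argument, a smooth path of cohomologous invariant symplectic forms is induced by an equivariant isotopy.

\subsubsection*{Smooth functions}
A function on a relatively open subset of $\Delta$ is smooth if it extends locally to a smooth function on $\g^*$. By Whitney's extension theorem, this holds if it is smooth in the interior and all its derivatives extend continuously. We also use three classical facts, each with smooth dependence on parameters (see \cite{whitney,malgrange,ab,es}).
\begin{enumerate}[label=(S\arabic*),leftmargin=*]
\item\label{S1} A smooth function of $w\in\C$ that has weight $r\geq0$ under rotation is $w^r$ times a smooth function of $|w|^2$.
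\item\label{S2} A smooth complex function on an open subset of $\C^n$ is divisible by $w_j$ if and only if it vanishes on $\{w_j=0\}$ together with all its $\bar w_j$-derivatives. So divisibility can be checked near a dense subset of $\{w_j=0\}$.
\item\label{S3} A smooth family of complex structures on a surface has smooth families of local holomorphic coordinates. On a sphere it has, locally in the parameter, a smooth family of biholomorphisms to $\PP^1=\C\cup\{\infty\}$.
\end{enumerate}

\section{Compact complexity one $T$-spaces and their invariants}\label{sec:prelim}

\subsection{Charts and exceptional points}
A {\bf chart} is an equivariant open symplectic embedding $z\colon U\to\C^n$ of a connected invariant open subset of $M$, where $T$ acts diagonally on $\C^n$ with weights $\eta_1,\dots,\eta_n$. Since the action is effective, $T$ is identified with $\{t\in(S^1)^n\mid t^a=1\}$ for a primitive $a\in\Z^n$, whose sign we regard as part of the chart. Then $\sum a_j\eta_j=0$, and
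\[
\Phi=\mathrm{const}+\sum_j x_j\eta_j,\qquad x_j=\tfrac12|z_j|^2 .
\]
The {\bf defining monomial} $P(z)=\prod_j z_j^{a_j}$ is invariant. For $p\in U$ set
\[
I=\{j\mid z_j(p)=0\},\qquad I_\pm=\{j\in I\mid \pm a_j>0\},\qquad N_\pm=\sum_{j\in I_\pm}|a_j|.
\]
The stabilizer of $p$ is $H=\{t\in(S^1)^I\mid t^a=1\}$.

The chart is {\bf centered} at $p$ if $N_++N_-\ge1$. In that case the slice representation is $\C^I$, the weights $\eta_j$ with $j\notin I$ form a basis of $\mathrm{Ann}(\h)$, and $T\cdot p$ is also an orbit of $(S^1)^n$. Every point has a centered chart. Indeed, by the local normal form theorem \cite{gs,marle}, a neighborhood of $T\cdot p$ is modeled on $T\times_H(\mathrm{Ann}(\h)\times\C^I)$, and this model is toric for
\begin{equation}\label{eq:G}
G=T\times_H(S^1)^I\cong(S^1)^n .
\end{equation}

A point is {\bf exceptional} if its slice representation has no nonzero fixed vector. This happens exactly when $N_++N_-\geq 2$. We write $E\subset M$ for the closed set of exceptional points. A non-exceptional point has a centered chart with $a=e_1$, and then $(\Phi,z_1)\in\Delta\times\C$ are local coordinates on $M/T$. By \ref{S1}, an invariant function is smooth there exactly when it is smooth in these coordinates.

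On a fiber of $\Phi$, the values of $x$ fill a segment parallel to $a$. Over a point of the segment lies a circle of orbits parametrized by $\arg P$, unless $N_++N_->0$, in which case there is a single orbit. The segment cannot be continued in the direction $-a$ where $N_+>0$, nor in the direction $a$ where $N_->0$. As fibers are connected, the fiber through $p$ is a single orbit exactly when $N_+N_->0$. Such points are {\bf short}, and all others are {\bf tall}.

Let $Z\subset E$ be the closed set of short points, $\Ds=\Phi(Z)$ and $\Dt=\Delta\smallsetminus\Ds$. For $j\in I_+$ and $k\in I_-$, the function $|a_k|x_j+a_jx_k$ is a nonconstant affine function of $\Phi$ with a minimum at $p$. Hence $\Ds\subset\partial\Delta$, and $Z$ is a finite union of codimension four components of fixed sets of circles. Every invariant neighborhood of a short point $p$ contains $\Phi^{-1}(V)$ for some neighborhood $V$ of $\Phi(p)$.

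If $\tau$ is a smooth invariant $\g$-valued function, then $\psi_\tau(p)=\exp(\tau(p))\cdot p$ is an equivariant diffeomorphism that preserves each orbit. Differentiating gives
\begin{equation}\label{eq:twist}
\psi_\tau^*\omega=\omega+\langle d\Phi\wedge d\tau\rangle .
\end{equation}

\subsection{The skeleton and the painting}\label{sec:painting}
We follow \cite{kt2,kt3,ckt}. The {\bf skeleton} is $S=(E\smallsetminus Z)/T$. An {\bf isomorphism of skeleta} is a homeomorphism that preserves moment map values, stabilizers and slice representations.

There are a closed connected oriented surface $\Sigma$ and a map $f_0$ such that
\[
(\Phi,f_0)\colon (M\smallsetminus Z)/T\to\Dt\times\Sigma
\]
is a homeomorphism that preserves the orientation of each reduced space. A {\bf painting} is a continuous map $S\to\Sigma$ that is injective on each fiber of $\Phi$. The painting $f_0|_S$ does not depend on $f_0$, up to homeomorphisms of $\Sigma$ and homotopy through paintings \cite[Proposition 1.2]{kt3}. We say that $M$ has {\bf trivial painting} if $f_0|_S$ is homotopic through paintings to a locally constant one.

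\subsection{Standard functions}
A {\bf standard function} near $p\in E$ is a function of the form
\[
F=e^{h(x)}P(z),
\]
where $z$ is a chart and $h$ is a smooth complex function near $x(p)\in\R^n$. It is a smooth invariant map to $\PP^1$, defined off $Z$.

\begin{lemma}\label{lem:standard}
For a suitable invariant neighborhood $U$ of $p$, the map $(\Phi,F)$ induces a homeomorphism from $(U\smallsetminus Z)/T$ onto an open subset of $\Dt\times\PP^1$. If $p$ is short, we can take $U=\Phi^{-1}(V)$, and the image is $(V\cap\Dt)\times\PP^1$. On the non-exceptional orbits the map is a diffeomorphism that preserves the orientation of the reduced spaces.
\end{lemma}

\begin{proof}
Along a segment $x+sa$ near $x(p)$ we have
\[
\frac{d}{ds}\log|F|=\sum_{a_j\neq0}\frac{a_j^2}{2x_j}+O(1)>0,
\]
because some $x_j$ with $a_j\ne0$ is small. Also $F=0$ at an end with $N_+>0$, and $F=\infty$ at an end with $N_->0$. This gives injectivity, and it gives the image when $p$ is short. If $p$ is tall, say with $N_-=0$, every nearby segment starts near $x(p)$ with $F=0$ and continues for a definite length. So the image contains a neighborhood of $(\Phi(p),0)$. The inverse is continuous by local compactness.

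The reduced form is $ds\wedge d\arg P$, so the inequality proves the last claim where $F\neq0,\infty$. At a non-exceptional zero or pole, $F^{\pm1}$ is a single coordinate $z_j$ times a nonvanishing smooth function, and the claim holds there too.
\end{proof}

\section{Straightening a trivial painting}\label{sec:straight}

\subsection{Standard atlases}
For $p\in E$, let $\Gamma_p=\mathrm{PGL}_2(\C)$ if $N_+=N_-=1$. Otherwise let $\Gamma_p$ be the group of maps $u\mapsto cu^{\pm1}$ with $c\in\C^*$. Two standard functions are {\bf equivalent} at $p$ if $F'=g(\Phi)\cdot F$ near $p$ for a smooth $\Gamma_p$-valued map $g$. They are then equivalent at all nearby points of $E$. So equivalence classes of germs of standard functions form a sheaf $\mathcal F$ on $E/T$.

\begin{definition}
A {\bf standard atlas} is a global section of $\mathcal F$.
\end{definition}

We construct such a section one stratum at a time. Fix a chart and an exceptional point $p$ in it, with $I$ and $H$ as above. Let $O$ be the set of points of the chart whose vanishing coordinates are exactly those in $I$. Choose a splitting $\g=\h\oplus\mathfrak k$ and put $\beta=\Phi|_{\mathfrak k}$.

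The slice $\{z_j>0\text{ for all }j\notin I\}$ is $H$-invariant and has coordinates $(\beta,w)$, where $w=(z_j)_{j\in I}$. On it, $\omega$ is the standard form $\omega_0$ in $w$, and $x$ is an affine function of $\beta$ and $y(w)=(x_j)_{j\in I}$. Invariant functions near $O$ are the same as $H$-invariant functions of $(\beta,w)$. Put $P_I(w)=\prod_{j\in I}w_j^{a_j}$.

\begin{lemma}\label{lem:slice}
Up to inversion, the standard functions near a point of $O$ are exactly the functions
\begin{equation}\label{eq:slice}
F(\beta,w)=e^{h(\beta,\,y(\phi_\beta w))}P_I(\phi_\beta w),
\end{equation}
where $h$ is smooth and $\phi_\beta$ is a smooth family of germs of $H$-equivariant symplectomorphisms of $(\C^I,0)$.
\end{lemma}

\begin{proof}
Consider a second chart near a point of $O$. After reordering its coordinates and possibly changing the sign of its exponent vector, its slice has coordinates $(\beta,w')$ with the same representation $\C^I$ and the same monomial $P_I$. By the implicit function theorem, moving points by $t_0\exp(\kappa)$, with $t_0\in T$ fixed and $\kappa\in\mathfrak k$ small, identifies the two slices $H$-equivariantly. This identification preserves $\beta$. It also preserves $\omega$ on each level set of $\beta$, where the $\mathfrak k$-directions are null. Thus $w'=\phi_\beta(w)$, and standard functions of the second chart have the form \eqref{eq:slice}.

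Conversely, the map $(\beta,w)\mapsto(\beta,\phi_\beta w)$ extends to an equivariant local diffeomorphism $\psi$ that preserves $\Phi$. Let $\lambda_0$ be an invariant primitive of $\omega_0$. On the slice, $\psi^*\lambda_0-\lambda_0$ is closed for each fixed $\beta$. By the Poincar\'e lemma and averaging, it equals $d\kappa+\langle d\beta,\tau\rangle$ for invariant functions $\kappa$ and $\tau$, with $\tau$ valued in $\mathfrak k$. The form $\psi^*\omega-\omega$ is basic, so it equals $-\langle d\Phi\wedge d\tau\rangle$. By \eqref{eq:twist}, $z\circ\psi\circ\psi_\tau$ is a chart, and \eqref{eq:slice} is standard in it.
\end{proof}

\begin{lemma}\label{lem:linear}
An $H$-equivariant linear symplectomorphism $L$ of $\C^I$ is unitary if and only if $P_I\circ L=g\cdot P_I$ for some $g\in\Gamma_p$.
\end{lemma}

\begin{proof}
The character group of $H$ is $\Z^I/\Z a|_I$, and $\sum_{j\in I}|a_j|\ge2$. Two coordinates have the same character only if $a|_I=\pm(e_j-e_k)$, that is, if $N_+=N_-=1$. So a unitary $L$ is diagonal, except in this case, where it may have a $U(2)$ block. Either way it transforms $P_I$ by an element of $\Gamma_p$.

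Conversely, $L$ is automatically complex linear, hence unitary, unless two characters (possibly the same one) are mutually inverse. This means that $a|_I=\pm(e_j+e_k)$, where $j=k$ is allowed. Then $L$ acts by scalars on the remaining coordinates, and the hypothesis reads $(w_j\circ L)(w_k\circ L)=c\,w_jw_k$. Unique factorization in $\C[w,\bar w]$ shows that $L$ is complex linear.
\end{proof}

\begin{proposition}\label{prop:atlas}
Every compact complexity one $T$-space has a standard atlas.
\end{proposition}

\begin{proof}
We first show that a section of $\mathcal F$ over a closed subset of $O/T$ extends to all of $O/T$, which we identify with an open subset of $\mathfrak k^*$.

Let $F$ be as in \eqref{eq:slice}, and let $d=\sum_{j\in I}a_j$. For $t\in[0,1]$ put
\[
\phi_{\beta,t}(w)=t^{-1}\phi_\beta(tw),\qquad
F_t(\beta,w)=t^{-d}F(\beta,tw)=e^{h(\beta,\,t^2y(\phi_{\beta,t}w))}P_I(\phi_{\beta,t}w).
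\]
The symplectomorphisms $\phi_{\beta,t}$ depend smoothly on $(\beta,t)$, and $\phi_{\beta,0}$ is linear. Write its polar decomposition as $U_\beta e^{Y_\beta}$, with $U_\beta$ unitary and $Y_\beta$ symmetric. The maps $U_\beta$ and $e^{sY_\beta}$ are symplectic and commute with $H$. Given a smooth function $t(\beta)$ with values in $[0,1]$, define
\[
\widetilde F(\beta,w)=F_{t(\beta)}\big(\beta,\,e^{(t(\beta)-1)Y_\beta}w\big).
\]
By Lemma \ref{lem:slice}, $\widetilde F$ is standard. It equals $F$ where $t\equiv1$. Where $t\equiv0$ it equals $e^{h(\beta,0)}P_I(U_\beta w)$, which is equivalent to $P_I(w)$ by Lemma \ref{lem:linear}.

We claim that the class of $\widetilde F$ depends only on the class of $F$. Let $F'$ also have the form \eqref{eq:slice}, with $F'=g(\beta,\Phi_H(w))\cdot F$, where $\Phi_H$ is the quadratic moment map of $\C^I$. Then
\begin{equation}\label{eq:scaled}
F'_t=g(\beta,t^2\Phi_H(w))\cdot F_t .
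\end{equation}
This is clear if $g$ has the form $u\mapsto cu$, or if $d=0$. The only other possibility is that $g$ has the form $u\mapsto c/u$. Then $F'_tF_t=t^{-2d}c$, and letting $t\to0$ forces $d=0$. At $t=0$, equation \eqref{eq:scaled} and Lemma \ref{lem:linear} show that $\phi'_{\beta,0}\phi_{\beta,0}^{-1}$ is unitary, so $Y'_\beta=Y_\beta$. Since $e^{sY_\beta}$ preserves $\Phi_H$, equation \eqref{eq:scaled} proves the claim.

A section over a closed subset of $O/T$ extends to an open neighborhood $W$. Choose $t$ equal to $1$ near the closed subset and supported in $W$. The classes of the functions $\widetilde F$ on $W$, together with the class of $P_I$ off the support of $t$, give the desired extension.

Now let $E_k\subset E/T$ be the compact set of orbits whose stabilizer has dimension at least $k$. Locally, $E_k\smallsetminus E_{k+1}$ is a set $O/T$ as above. A section over $E_{k+1}$ extends to a closed neighborhood of $E_{k+1}$ in $E_k$. The rest of $E_k$ is covered by finitely many compact sets, each contained in some $O/T$. We extend over them one at a time, using that sections over two closed sets glue if they agree on the intersection. Descending induction on $k$ finishes the proof.
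\end{proof}

\subsection{A smooth model for the orbit space}
Fix a standard atlas. From now on $F$ denotes a local representative of it. By Lemma \ref{lem:standard}, the maps $(\Phi,F)$ and the coordinates at non-exceptional orbits are smoothly compatible charts on $(M\smallsetminus Z)/T$.

Near a short value, $(\Phi,F)$ identifies this space with $(V\cap\Dt)\times\PP^1$, and we glue in $V\times\PP^1$. The transition maps extend smoothly over the short values, by the definition of equivalence. The result is a proper submersion
\[
\pi\colon Q\to\Delta
\]
whose fibers are closed connected oriented surfaces. Parallel transport along the segments from an interior point of $\Delta$ gives a smooth trivialization $(\pi,f_0)\colon Q\to\Delta\times\Sigma$. If $Z\ne\emptyset$, then $\Sigma$ is a sphere. We use this $f_0$ to compute the painting. Let $\bar S$ be the closure of $S$ in $Q$.

Near a short point, let $x^+(\alpha)$ and $x^-(\alpha)$ be the ends of the segment over $\alpha\in V$ at which $N_+>0$ and $N_->0$, respectively.

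\begin{lemma}\label{lem:collar}
In a chart $V\times\PP^1$ about a short value,
\[
\bar S=\{(\alpha,0)\mid N_+(x^+(\alpha))\ge2\}\cup\{(\alpha,\infty)\mid N_-(x^-(\alpha))\ge2\}.
\]
Moreover, there is a homotopy $r_s\colon\bar S\to\bar S$ with $r_0=\mathrm{id}$, $r_s(S)\subset S$ and $r_1(\bar S)\subset S$, such that each $r_s$ maps each fiber of $\pi|_{\bar S}$ injectively into a fiber.
\end{lemma}

\begin{proof}
Let $p$ be the short point, with index sets $I_\pm$. Put
\[
b^-=\sum_{j\in I_+}a_je_j,\qquad b^+=b^--a,\qquad v=\sum_j b^-_j\eta_j=\sum_jb_j^+\eta_j .
\]
The vector $b^\pm$ is nonnegative on $I$ and zero on $I_\pm$. So for small $s>0$ the ends of the segment over $\alpha+sv$ are $x^\pm(\alpha)+sb^\pm$. These ends are distinct, so $\alpha+sv\in\Dt$, and $N_\pm(x^\pm)$ is unchanged. The displayed set is closed and agrees with $S$ over $\Dt$, so it equals $\bar S$.

If $\rho\geq0$ is a small bump function supported in $V$, then $(\alpha,u)\mapsto(\alpha+s\rho(\alpha)v,u)$ preserves $\bar S$ and $S$, and is injective on fibers. For $s=1$ it moves the points with $\rho>0$ into $S$. Compose finitely many such homotopies, chosen so that the sets $\{\rho>0\}$ cover $\Ds$.
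\end{proof}

The atlas gives $Q$ two further structures. First, the functions $F$ define a fiberwise complex structure near $\bar S\cup\pi^{-1}(\Ds)$. We extend it, after shrinking its domain, to a fiberwise complex structure $j_0$ on $Q$.

Second, at each $y\in\bar S$ we have $F(y)\in\{0,\infty\}$, and the relevant group $\Gamma_p$ preserves $\{0,\infty\}$. So the germ of the local section $\{F=F(y)\}$ does not depend on the representative $F$. These germs fit together into a subset $R\subset Q$ containing $\bar S$, such that $\pi\colon R\to\Delta$ is a local diffeomorphism.

\subsection{The quotient map}
Fix a complex structure $j_1$ on $\Sigma$ that induces its orientation.

\begin{proposition}\label{prop:f}
Suppose that $f_0|_S$ is homotopic through paintings to a locally constant painting $f_1$. Then there is a smooth invariant map $f\colon M\smallsetminus Z\to\Sigma$ such that $(\Phi,f)$ induces a homeomorphism $(M\smallsetminus Z)/T\to\Dt\times\Sigma$ and $f|_S=f_1$. Moreover, near each $p\in M$ one of the following holds, for a centered chart and a holomorphic coordinate $u$ on $\Sigma$.
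\begin{enumerate}[label=(\alph*),leftmargin=*]
\item\label{a} The point $p$ is not exceptional, $a=e_1$, and $u\circ f$ is a smooth function of $(\Phi,z_1)$. It vanishes at $p$ and is an orientation-preserving local diffeomorphism in $z_1$.
\item\label{b} The point $p$ is tall and exceptional, $N_-=0$, and $u\circ f=Fe^{k(\Phi,F)}$, where $k$ is smooth, and holomorphic in $F$.
\item\label{c} The point $p$ is short, $u\colon\Sigma\to\PP^1$ is a biholomorphism, and
\[
u\circ f=e^{k(\Phi)}\,\frac{F+b(\Phi)}{1+c(\Phi)F}
\]
for smooth functions $k,b,c$ that vanish at $\Phi(p)$. Here $b\equiv0$ if $N_+\geq2$, and $c\equiv0$ if $N_-\ge2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Identify $Q$ with $\Delta\times\Sigma$ by $(\pi,f_0)$. Follow the homotopy $f_0\circ r_s$ of Lemma \ref{lem:collar} by the given homotopy precomposed with $r_1$. This gives a homotopy $f_s\colon\bar S\to\Sigma$, injective on fibers, from $f_0$ to a locally constant extension of $f_1$.

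Since $\bar S$ is compact and $\pi|_{\bar S}$ is locally injective, the pairs of distinct points of $\bar S$ in a common fiber form a compact set. So injectivity on fibers survives uniform approximation. After shrinking $R$, we may therefore assume that $f_s$ is defined and smooth on $[0,1]\times R$, that it equals $f_0$ for $s=0$, and that it is locally constant for $s=1$.

Join $j_0$ to $j_1$ by a smooth path $j_s$ of fiberwise complex structures. We look for a smooth time-dependent vertical vector field $v_s$ on $\Delta\times\Sigma$ such that
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $v_s(\pi(y),f_s(y))=\partial_sf_s(y)$ for all $y\in R$ near $\bar S$;
\item $\partial_sj_s+\mathcal L_{v_s}j_s=0$ near $\{(s,\pi(y),f_s(y))\mid y\in\bar S\}$ and near $[0,1]\times\Ds\times\Sigma$.
\end{enumerate}
Both conditions are affine in $v_s$ and involve only derivatives along the fibers. By a partition of unity on $[0,1]\times\Delta$, it suffices to find $v_s$ for $(s,\alpha)$ near a given $(s_0,\alpha_0)$.

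Let $y_1(\alpha),\dots,y_m(\alpha)$ be the local sections of $R$ through the points of $\bar S$ over $\alpha_0$. They contain all points of $\bar S$ over a neighborhood of $\alpha_0$. If $\alpha_0\in\Dt$, use \ref{S3} to choose $j_s$-holomorphic coordinates $u_s$ on disjoint discs centered at the points $f_s(y_i(\alpha))$. Define $v_s$ by $\partial_su_s+du_s(v_s)=0$ near the centers, and cut it off. If $\alpha_0\in\Ds$, then $\Sigma$ is a sphere and $m\le2$ by Lemma \ref{lem:collar}. So we can take for $u_s$ a biholomorphism to $\PP^1$ that sends the points $f_s(y_i(\alpha))$ into $\{0,\infty\}$, and define $v_s$ on all of $\Sigma$ by the same equation.

Let $f$ be the $\Sigma$-component of the time one map of $v_s$. It is a smooth trivialization of $Q$. By (i), it equals $f_1$ on $R$ near $\bar S$, so it is locally constant there. By (ii), it is fiberwise $(j_0,j_1)$-holomorphic near $\bar S\cup\pi^{-1}(\Ds)$. This gives \ref{a} and \ref{b}. Near a short value, $f$ is a smooth family of M\"obius transformations of $F$, and we choose $u$ so that the one at $\Phi(p)$ is the identity. If $N_+\ge2$, then $(\Phi(p),0)\in\bar S$, so $f$ is constant along $\{F=0\}$ and $b\equiv0$. The same argument applies to $c$.
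\end{proof}

\section{Spaces with trivial painting are K\"ahler}\label{sec:kahler}

In this section the painting is trivial, and $f$ is as in Proposition \ref{prop:f}.

\subsection{Adapted polarizations}
For a complex tangent vector $v$, put $\q(v)=i\omega(v,\bar v)$.

\begin{definition}
An {\bf adapted polarization} on an invariant open set $U$ is an invariant involutive Lagrangian subbundle $\cP\subset TU\otimes\C$ such that $df(\cP)=0$ off $Z$, and $\q>0$ on the nonzero vectors of $\cP\cap\ker d\Phi$. It is {\bf positive} if $\q>0$ on all nonzero vectors of $\cP$.
\end{definition}

By the Newlander--Nirenberg theorem, a positive adapted polarization is the bundle $T^{0,1}$ of an invariant compatible complex structure, for which $f$ is holomorphic. An adapted polarization contains no nonzero vector $\xi^\#$ with $\xi\in\g_\C$, since such a vector lies in $\ker d\Phi$ and has $\q=0$.

Let $A$ be a smooth invariant function with values in the symmetric maps $\g_\C^*\to\g_\C$. We set
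\[
\cP^A=\{v+(A\,d\Phi(v))^\#\mid v\in\cP\}.
\]
Then $(\cP^A)^B=\cP^{A+B}$, because $d\Phi(\xi^\#)=0$. On the open dense set where $T$ acts freely, $(\alpha,u)=(\Phi,f)$ are coordinates on the quotient. We call $A$ {\bf Hessian} if, on this set, it is holomorphic in $u$ and $\partial_\alpha A$ is totally symmetric. For a real constant $C$, we write $iC$ for the inner product multiplied by $iC$; it is Hessian.

\begin{lemma}\label{lem:shear}
Let $\cP$ be an adapted polarization.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item The bundle $\cP^A$ is an adapted polarization if and only if $A$ is Hessian.
\item The function $A$ is determined by $\cP$ and $\cP^A$.
\item On any compact set, $\cP^{iC}$ is positive for all large $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\omega(\xi^\#,v)=-\langle d\Phi(v),\xi\rangle$ and $A$ is symmetric, the automorphism $v\mapsto v+(A\,d\Phi(v))^\#$ preserves $\omega$. It also preserves $df$ and $d\Phi$, and it is the identity on $\ker d\Phi$. So in (1) only involutivity is at stake, and this can be checked on the free set.

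There the annihilator of $\cP$ is spanned by $df$ and the components of an invariant $\g_\C$-valued one-form $\Theta$ with $\Theta(\xi^\#)=\xi$. The form $d\Theta$ is basic, so it is built from $d\Phi$, $df$ and $d\bar f$. Hence involutivity is equivalent to $d\Theta\wedge df=0$. Passing to $\cP^A$ replaces $\Theta$ by $\Theta-A\,d\Phi$, and $d(A\,d\Phi)\wedge df=0$ says exactly that $A$ is Hessian. The form $\Theta$ is unique modulo $df$, which proves (2).

For (3), a direct computation gives
\begin{equation}\label{eq:positive}
\q\big(v+(iC\,d\Phi(v))^\#\big)=\q(v)+2C|d\Phi(v)|^2 .
\end{equation}
The claim follows from compactness of the unit sphere bundle of $\cP$.
\end{proof}

\subsection{Local existence and uniqueness}

\begin{lemma}\label{lem:existence}
Each $p\in M$ has an invariant neighborhood with an adapted polarization $\bigcap_j\ker dw_j$, where $w$ is a smooth equivariant map to $\C^n$ such that $u\circ f=P(w)$, and $w_j(p)=0$ exactly when $j\in I$.
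\end{lemma}

\begin{proof}
Use the chart and the coordinate $u$ of Proposition \ref{prop:f}. We first find smooth functions $w_j$ and $\zeta_j$, of weights $\eta_j$ and $-\eta_j$, and an invariant $\g_\C$-valued function $\tau$, such that $u\circ f=P(w)$ and
\begin{equation}\label{eq:lambda}
\omega=d\lambda,\qquad \lambda=\sum_j\zeta_j\,dw_j-\langle d\Phi,\tau\rangle .
\end{equation}

In case \ref{a}, put $w_1=u\circ f$. For $j\ge2$, put $w_j=z_j$ and $\zeta_j=-\frac i2\bar z_j$. For each fixed value of $\Phi$, solve the $\bar\partial$-equation $d\zeta_1\wedge dw_1=\frac i2dz_1\wedge d\bar z_1$ on a disc, with $\zeta_1$ depending smoothly on that value. The Poincar\'e lemma with parameters gives
\[
-\tfrac i2\bar z_1\,dz_1=\zeta_1\,dw_1+d\kappa-\langle d\Phi,\tau\rangle
\]
for some functions $\kappa$ and $\tau$ of $(\Phi,z_1)$. This proves \eqref{eq:lambda}.

In cases \ref{b} and \ref{c}, write $F=e^{h(x)}P(z)$. Choose $\tilde h(x)$ whose partial derivatives $h_j$ satisfy $\sum a_jh_j=h$, and put
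\[
\hat w_j=z_je^{h_j},\qquad\hat\zeta_j=-\tfrac i2\bar z_je^{-h_j}.
\]
Then $F=P(\hat w)$. Also $\omega=\sum d\hat\zeta_j\wedge d\hat w_j$, because $\sum dx_j\wedge dh_j=0$.

Next we define a smooth family $\gamma(\alpha,\cdot)$ of equivariant local biholomorphisms of $\C^n$, near the orbit of $\hat w(p)$. In case \ref{b}, pick $j\in I_+$ and let $\gamma$ multiply $\hat w_j$ by $e^{k(\alpha,P)/a_j}$. In case \ref{c}, pick $j\in I_+$ and $l\in I_-$, and let $\gamma$ act by
\[
\hat w_j\mapsto e^{k(\alpha)/a_j}\Big(\hat w_j+b(\alpha)\frac{\hat w_j}{P}\Big),\qquad
\hat w_l\mapsto \hat w_l+c(\alpha)\,\hat w_lP .
\]
If $b\not\equiv0$, then $I_+=\{j\}$ and $a_j=1$, so $\hat w_j/P$ is holomorphic and vanishes where $\hat w_l=0$. The analogous statement holds for $c$. In both cases $w=\gamma(\Phi,\hat w)$ satisfies $P(w)=u\circ f$. Substituting $d\hat w=(\partial_{\hat w}\gamma)^{-1}(dw-\partial_\alpha\gamma\,d\Phi)$ into $\sum\hat\zeta_j\,d\hat w_j$ gives \eqref{eq:lambda}.

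We now remove $\tau$. As $\lambda$ is an invariant primitive of $\omega$, we have $i\sum\zeta_jw_j\eta_j=\Phi-\Phi_0$ for a constant $\Phi_0$. Replace $w_j$ by $e^{i\langle\eta_j,\tau\rangle}w_j$ and $\zeta_j$ by $e^{-i\langle\eta_j,\tau\rangle}\zeta_j$. This leaves $P(w)$ unchanged, and turns $\sum\zeta_j\,dw_j$ into $\lambda+d\langle\Phi-\Phi_0,\tau\rangle$. So now
\[
\omega=\sum_j d\zeta_j\wedge dw_j .
\]
Since $\omega$ is nondegenerate, the $d\zeta_j$ and $dw_j$ form a coframe. Hence $\cP=\bigcap\ker dw_j$ is an invariant involutive Lagrangian subbundle, and it is killed by $df$.

It remains to check the sign of $\q$. At $p$ we have $\ker d\Phi=\C^I\oplus T_p(T\cdot p)$, and the second summand is the kernel of $\omega$ on this space. For $j\in I$, the restriction of $dw_j$ to $\ker d\Phi$ is a nonzero multiple of $dz_j$. The one exception is $j=1$ in case \ref{a}, where it is an orientation-preserving real linear function of $dz_1$. So $\cP_p\cap\ker d\Phi$ projects into the $(0,1)$-space of a compatible complex structure on $\C^I$.

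This projection is injective. Indeed, $dw_j(\xi^\#)=i\langle\eta_j,\xi\rangle w_j$ and $w_j(p)\ne0$ for $j\notin I$, so $\xi^\#\in\cP_p$ forces $\xi\in\h_\C$. Thus the condition on $\q$ holds at $p$. It is an open condition by \eqref{eq:positive}.
\end{proof}

\begin{lemma}\label{lem:uniqueness}
If $\cP$ and $\cP'$ are adapted polarizations on the same open set, then $\cP'=\cP^A$ for a unique Hessian $A$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:shear}, it suffices to find a smooth invariant symmetric $A$ near a given point, and we may assume that $\cP$ is given by Lemma \ref{lem:existence}. Replace both polarizations by their images under $iC$ with $C$ large, so that they are positive. This multiplies $w_j$ by $e^{C\langle\eta_j,\Phi\rangle}$ and does not change $P(w)$. Now the $w_j$ are holomorphic coordinates for the complex structure defined by $\cP$.

By positivity, $\cP'$ is the graph of a map $\mu\colon\cP\to\overline{\cP}$, which we write as
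\[
\mu(v)=\sum_{j,k}\mu_{jk}\,\omega(\partial_{w_k},v)\,\partial_{w_j}.
\]
The matrix $\mu_{jk}$ is symmetric because $\cP'$ is Lagrangian, and $\mu_{jk}$ has weight $\eta_j+\eta_k$. Where no coordinate vanishes, put $b_{jk}=\mu_{jk}/(w_jw_k)$. Since $df$ is a multiple of $\sum a_j\,dw_j/w_j$ and kills $\cP'$,
\begin{equation}\label{eq:relation}
\sum_ja_jb_{jk}=0\qquad\text{for all }k .
\end{equation}

We claim that $b_{jk}$ extends smoothly. By \ref{S2}, it is enough to check this near a point where exactly one coordinate $w_m$ vanishes. There $b_{jk}$ is smooth for $j,k\neq m$. If $a_m\ne0$, equation \eqref{eq:relation} shows first that $b_{mk}$ is smooth for $k\neq m$, and then that $b_{mm}$ is. If $a_m=0$, the circle that rotates $w_m$ alone lies in $T$, and the claim follows from \ref{S1}.

By \eqref{eq:relation}, $b_{jk}=\langle\eta_j,B\eta_k\rangle$ for a smooth invariant symmetric $B\colon\g^*_\C\to\g_\C$. Write $\xi^\#=X'\xi+X''\xi$, with $X'\xi\in\overline\cP$ and $X''\xi\in\cP$. Since $X'\xi=i\sum\langle\eta_j,\xi\rangle w_j\partial_{w_j}$, we get $\mu=X'B\,d\Phi$.

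The map $\Xi=d\Phi\circ X''$ is symmetric, because orbits are isotropic. Also $1-\Xi B$ is invertible. Indeed, if $\Xi B\beta=\beta$, then $v=X''B\beta$ satisfies $d\Phi(v)=\beta$ and $v+\mu(v)=(B\beta)^\#\in\cP'$. This forces $v=0$, and so $\beta=0$.

Finally, for $v\in\cP$ put $v'=v-X''B\,d\Phi(v)\in\cP$. Then $d\Phi(v')=(1-\Xi B)\,d\Phi(v)$ and $v+\mu(v)=v'+(B\,d\Phi(v))^\#$. So $\cP'=\cP^A$ with $A=B(1-\Xi B)^{-1}$, which is symmetric.
\end{proof}

\subsection{Gluing}

\begin{lemma}\label{lem:smooth}
Near a tall point, a Hessian $A$ is a smooth function of $(\Phi,f)$. If $A$ is defined on $\Phi^{-1}(V)$, it is a smooth function of $\Phi$.
\end{lemma}

\begin{proof}
The first claim is clear at non-exceptional points. Near a tall exceptional point $p$, the function $A(\alpha,u)$ is continuous, and for $u\neq f(p)$ it is smooth and holomorphic in $u$. So it is given by a Cauchy integral over a small circle about $f(p)$, and is smooth.

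If $A$ is defined on $\Phi^{-1}(V)$, it is holomorphic on each compact reduced surface, so it depends only on $\Phi$. It remains to check smoothness at a short value. In a chart, $A$ is invariant under $(S^1)^n$. By \ref{S1} it is a smooth function of $x$, constant in the direction $a$. Each $\alpha$-derivative of $A$ in the interior of $\Delta$ is a derivative of this function with constant coefficients. Such a derivative is continuous and constant on fibers, so it extends continuously to the boundary of $\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Kahler}]
{\bf Step 1: near a fiber.} By Lemma \ref{lem:existence}, there is an adapted polarization on a neighborhood of each short fiber.

Let $\alpha_0\in\Dt$. There are a convex neighborhood $V$ of $\alpha_0$, a finite cover of $\Sigma$ by discs $D_k$, and adapted polarizations $\cP_k$ on the sets $(\Phi,f)^{-1}(V\times D_k)$. By Lemmas \ref{lem:uniqueness} and \ref{lem:smooth}, $\cP_l=\cP_k^{A_{kl}}$ for a cocycle of smooth Hessian functions $A_{kl}(\alpha,u)$. For each $\alpha\in V$ this cocycle has a class
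\[
o(\alpha)\in H^1(\Sigma,\mathcal O)\otimes\mathrm{Sym}^2\g_\C .
\]
By the same lemmas, $o(\alpha)$ does not depend on the choices.

Suppose that $o\equiv0$, as is automatic if $\Sigma$ is a sphere. Using a partition of unity on $\Sigma$ and a Green operator for $\bar\partial$, write $A_{kl}=A_k-A_l$ with $A_k$ holomorphic in $u$. These operations are linear and commute with $\partial_\alpha$, so the $A_k$ are smooth and Hessian. The polarizations $\cP_k^{A_k}$ then glue to an adapted polarization on $\Phi^{-1}(V)$.

{\bf Step 2: positive genus.} If $\Sigma$ is not a sphere, then $Z=\emptyset$ and $o$ is defined on all of $\Delta$. It is smooth and $\partial_\alpha o$ is totally symmetric. As $\Delta$ is convex, $o=\partial_\alpha^2c$ for a smooth map $c\colon\Delta\to H^1(\Sigma,\mathcal O)$.

The map $H^1(\Sigma,\R)\to H^1(\Sigma,\mathcal O)$ is a real isomorphism. So there is a smooth family $\theta(\alpha)$ of closed real one-forms on $\Sigma$ whose primitives $b_k(\alpha,\cdot)$ on the discs $D_k$ give a cocycle $b_l-b_k$ that represents $c(\alpha)$. View $\theta$ as a one-form on $\Delta\times\Sigma$, and put
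\[
\omega_t=\omega+t\,d\big((\Phi,f)^*\theta\big),\qquad\tau_k=(\partial_\alpha b_k)(\Phi,f).
\]
By \eqref{eq:twist}, $\omega_t=\psi_{t\tau_k}^*\omega$ over $D_k$. So each $\omega_t$ is symplectic with moment map $\Phi$, and $(M,\omega_1,\Phi)$ is isomorphic to $\comp$ by Moser's argument.

The maps $\psi_{\tau_k}$ preserve $\Phi$ and $f$. Hence the lemmas of this section hold for $\omega_1$, and the polarizations $\psi_{\tau_k}^*\cP_k$ are adapted for it. The pull-back adds $d\tau_k$ to the form $\Theta$ in the proof of Lemma \ref{lem:shear}. So the new cocycle is $A_{kl}-\partial_\alpha^2(b_l-b_k)$, whose class is zero. After replacing $\omega$ by $\omega_1$, we may assume that $o\equiv0$.

{\bf Step 3: over the polytope.} We now have an open cover of $\Delta$ and an adapted polarization on the preimage of each member. Let $\mathcal H$ be the sheaf on $\Delta$ of Hessians of smooth complex functions. By Lemmas \ref{lem:uniqueness} and \ref{lem:smooth}, the differences of these polarizations form a one-cocycle in $\mathcal H$. There is an exact sequence
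\[
0\to\mathrm{Aff}\to C^\infty\to\mathcal H\to0,
\]
where $\mathrm{Aff}$ is the constant sheaf of affine functions. Since $C^\infty$ is fine and $\Delta$ is contractible, $H^1(\Delta,\mathcal H)=H^2(\Delta,\mathrm{Aff})=0$. So the local polarizations can be corrected to a global adapted polarization $\cP$. For large $C$, the polarization $\cP^{iC}$ is positive by Lemma \ref{lem:shear}, and it defines the required complex structure.
\end{proof}

\section{Compact monotone complexity one $T$-spaces}\label{sec:monotone}

\subsection{Monotone spaces are equivariantly Fano}

\begin{proposition}\label{prop:radial}
Let $\comp$ be normalized monotone. Then $0$ is an interior point of $\Delta$, and each component of $S$ contains exactly one orbit over $0$. The painting $f_0|_S$ is homotopic through paintings to any locally constant map $S\to\Sigma$ that takes distinct values on distinct components. In particular, the painting is trivial.
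\end{proposition}

\begin{proof}
Take a chart centered at a point $p$ with stabilizer $H$. Let $N$ be the component through $p$ of the fixed set of the identity component of $H$. It is compact, so it contains a $T$-fixed point. Both $\Phi|_\h$ and the weights of $\h$ on $TM$ are constant along $N$. The normalization therefore gives $\Phi(p)|_\h=-\sum_{j\in I}\eta_j|_\h$. The $\eta_j$ with $j\notin I$ span $\mathrm{Ann}(\h)$, so
\[
-\Phi(p)=\sum_jb_j\eta_j\qquad\text{with }b_j=1\text{ for all }j\in I .
\]
For small $s>0$, all coordinates of $x(p)+sb$ are positive, so $(1-s)\Phi(p)$ is interior to $\Delta$. Applying this at a point of each facet shows that $0$ is interior.

Now let $p$ be tall and exceptional, with $N_-=0$, and let $m=\max_{j\in I}a_j$. For small $s>0$, the point
\[
x(p)+s\,(b-a/m)
\]
has nonnegative coordinates and lies over $(1-s)\Phi(p)$. Its vanishing coordinates are the $j\in I$ with $a_j=m$. If $m\ge2$, then $N_+\geq2$ at this point. If $m=1$, then $N_+$ has the same value as at $p$. In both cases we obtain a tall exceptional orbit. So the segment from $\Phi(p)$ to $0$ lifts to $S$ for a short time.

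The segment lies in $\Dt$, and $S\to\Dt$ is proper and locally injective, so the whole segment lifts. Since $S\subset R$ and $\pi\colon R\to\Delta$ is a local homeomorphism, the lifts are unique and depend continuously on the initial point. They define a deformation retraction $\rho_s$ of $S$ onto the finite set $S\cap\pi^{-1}(0)$, covering $\alpha\mapsto(1-s)\alpha$. By uniqueness of lifts, $\rho_s$ is injective on each fiber.

Hence $f_0\circ\rho_s$ is a homotopy of paintings. It ends at a locally constant map with distinct values on distinct components. Any two such maps are homotopic through paintings, since the configuration spaces of $\Sigma$ are connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Fano} and Corollary \ref{cor:FP}]
Rescaling $\omega$ and translating $\Phi$ do not affect the statement, so we may assume that the space is normalized. By Proposition \ref{prop:radial} and Theorem \ref{thm:Kahler}, it has an invariant compatible complex structure $J$. Then $c_1$ is a K\"ahler class, so $(M,J)$ is Fano. The action extends to an effective holomorphic $T_\C$-action, as it does on any compact K\"ahler Hamiltonian $T$-space \cite{gs-kahler}. The corollary is the case $n=3$.
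\end{proof}

\subsection{Complete invariants}\label{sec:invariants}
Let $\comp$ be monotone. The surface $\Sigma$ is a sphere, since otherwise $f$ would be a nonconstant holomorphic map from a Fano manifold to a curve of positive genus. So Step 2 above is not needed, and $f\colon M\smallsetminus Z\to\PP^1$ is holomorphic for $J$. As $Z$ has complex codimension two, $f$ is a rational function. By Propositions \ref{prop:f} and \ref{prop:radial}, we may prescribe its values on the components of $S$ to be any distinct points.

For general $q\in\PP^1$, the part of $f^{-1}(q)$ over the interior of $\Delta$ is connected and dense in the fiber, and $T$ acts freely on it. So it lies in one $T_\C$-orbit. The algebraic action of $T_\C$ is effective, so there is an equivariant rational map $\chi\colon M\dashrightarrow T_\C$. Then $(\chi,f)$ is a birational map to $T_\C\times\PP^1$.

For an invariant prime divisor $D$, let $\nu_D\in\ell$ be the order of $\chi$ along $D$. There are two kinds of such divisors.

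If $f$ is not constant on $D$, then $D$ contains no open orbit, so it is fixed by a circle. Hence it is the preimage of a facet of $\Delta$, and $\nu_D$ is the primitive inward normal. The facets that arise are those whose preimage has real codimension two. These are the facets on which the Duistermaat--Heckman function does not vanish identically \cite[Section 2.2.2]{css}.

Otherwise $D$ is a component of a fiber $f^{-1}(q)$, with some multiplicity $l_D$. If $\alpha\in\Delta$ is a regular value of $\Phi$, the orbit $(\Phi,f)^{-1}(\alpha,q)$ lies on exactly one such $D$. We define the {\bf slope function} by
\[
\sigma_q(\alpha)=\nu_D/l_D\in\ell\otimes\mathbb Q .
\]
Every component of $f^{-1}(q)$ occurs in this way, by the local forms in Proposition \ref{prop:f}.

\begin{lemma}\label{lem:birational}
Let $(M,\chi,f)$ and $(M',\chi',f')$ be as above, with the same Duistermaat--Heckman function and the same slope functions. Then $(\chi',f')^{-1}\circ(\chi,f)$ is an equivariant biholomorphism.
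\end{lemma}

\begin{proof}
The valuation of an invariant prime divisor is determined by its values on the eigenfunctions $r(f)\chi^m$, where $m\in\ell^*$ and $r$ is a rational function. For a divisor of the first kind, this value is $\langle m,\nu_D\rangle$. For one of the second kind it is $l_D\,\mathrm{ord}_q(r)+\langle m,\nu_D\rangle$, and the primitive vector $(\nu_D,l_D)$ is determined by $\nu_D/l_D$.

So $M$ and $M'$ have the same invariant divisorial valuations. A divisor contracted by an equivariant birational map is invariant. Hence our map is an isomorphism in codimension one, and it identifies the anticanonical rings. Both manifolds are Fano, so it is an isomorphism.
\end{proof}

\begin{lemma}\label{lem:slopes}
Let $\alpha_0$ be an interior point of $\Delta$ and let $p\in(\Phi,f)^{-1}(\alpha_0,q)$.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item Up to adding a constant in $\ell$, the germ of $\sigma_q$ at $\alpha_0$ is determined by the stabilizer and the slice representation of $p$. If $p$ is not exceptional, this germ is a constant in $\ell$.
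\item The sum $\sum_q\sigma_q$ is determined by the Duistermaat--Heckman function.
\end{enumerate}
\end{lemma}

\begin{proof}
If $p$ is not exceptional, the action is free near $p$ and the fiber of $f$ is smooth and reduced there. This gives (1) in that case.

Otherwise use the chart in Proposition \ref{prop:f}\ref{b}, where $I=I_+$ because $\alpha_0$ is interior. Near $p$, the components of $f^{-1}(q)$ are $D_j=\{z_j=0\}$ for $j\in I$. Choose a homomorphism $\varpi\colon G=(S^1)^n\to T$ that is the identity on $T$, and extend it to the complex tori. Let $\varpi_j\in\ell$ be its restriction to the $j$th circle.

The map $\chi/\varpi(z)$ is invariant. So it is a map to $T_\C$ from the product of a neighborhood of $\alpha_0$ and a punctured disc about $q$, and it has a winding class $c\in\ell$. Computing winding numbers around $D_j$ gives $l_{D_j}=a_j$ and $\nu_{D_j}=\varpi_j+a_jc$. Thus
\[
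\sigma_q(\alpha)=\varpi_j/a_j+c
\]
whenever $(\alpha-\alpha_0)|_\h$ lies in the interior of the cone spanned by the $\eta_k|_\h$ with $k\in I\smallsetminus\{j\}$. By \eqref{eq:G}, all these data except $c$ can be read off from the slice representation. This proves (1).

For a regular value $\alpha$, the map $\chi$ trivializes the orbibundle $\Phi^{-1}(\alpha)\to\PP^1$ away from finitely many points $q$, with winding $\sigma_q(\alpha)$ around $q$. So $\sum_q\sigma_q(\alpha)$ is its Chern number, up to sign. By \cite{dh}, this is a universal multiple of the derivative of the Duistermaat--Heckman function at $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classification}]
An isomorphism preserves both invariants. Conversely, suppose that the invariants of $M$ and $M'$ agree. Choose $f$ and $f'$ to take equal values on corresponding components of the skeleta. By Lemma \ref{lem:slopes}, each difference $\sigma_q-\sigma'_q$ is constant near every interior point of $\Delta$, with value in $\ell$. So it is a constant $c_q\in\ell$. Almost all $c_q$ vanish, and $\sum_qc_q=0$.

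Hence there is a rational map $r\colon\PP^1\dashrightarrow T_\C$ of order $c_q$ at each $q$. After multiplying $\chi'$ by $r(f')$, the slope functions agree. By Lemma \ref{lem:birational}, we may identify $M$ and $M'$ as complex $T$-manifolds.

The classes $[\omega]$ and $[\omega']$ are positive multiples of $c_1$ with the same volume, so they are equal. Both forms are invariant and K\"ahler, so Moser's argument gives an equivariant symplectomorphism. It intertwines the moment maps up to a translation, which is zero because the two polytopes are equal.
\end{proof}

\subsection{Extension to a toric action and finiteness}

\begin{proof}[Proof of Theorem \ref{thm:extension}]
Suppose that the action extends. The origin is interior to $\Delta$, so the part of the toric moment polytope over it is a segment whose interior lies in the interior of that polytope. Over the interior of the segment the action is free. Only the two orbits at its ends can be exceptional.

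Conversely, suppose that $\Phi^{-1}(0)$ contains at most two exceptional orbits. By Proposition \ref{prop:radial}, we can choose $f$ with $f(S)\subset\{0,\infty\}$. By Lemma \ref{lem:slopes}, for $q\neq0,\infty$ the function $\sigma_q$ is a constant in $\ell$. After multiplying $\chi$ by a rational function of $f$, all these constants are zero.

Then $(\chi,f)$ and $(\chi,cf)$ have the same slope functions for every $c\in\C^*$. By Lemma \ref{lem:birational}, the birational $\C^*$-action that rescales $f$ is an action by automorphisms. So the action of $T$ extends to an effective holomorphic action of $T\times S^1$. Averaging $\omega$ gives a cohomologous K\"ahler form invariant under this action, and the action is Hamiltonian because $M$ is simply connected. A $T$-equivariant Moser isotopy carries it to $(M,\omega)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
In each dimension there are finitely many normalized monotone toric manifolds up to equivalence (see \cite[Theorem 1.2]{css}). So it suffices to prove the second statement.

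By the boundedness of Fano manifolds \cite{kmm}, there is an $m=m(n)$ such that $-mK$ is very ample on every Fano $n$-fold, and only finitely many Hilbert polynomials occur. Embed $(M,J)$ in $\PP^N$ using a basis of $T$-eigenvectors in $H^0(M,-mK)$. Then $T_\C$ becomes a subtorus of the diagonal torus $\mathbb D\subset\mathrm{PGL}_{N+1}(\C)$. By Moser's argument, we may replace $\omega$ by a fixed multiple of the Fubini--Study form.

The stabilizer in $\mathbb D$ of the point $[M]$ of the Hilbert scheme acts effectively on $M$. If the action of $T$ does not extend to a toric one, then $T_\C$ is the identity component of this stabilizer. A torus acting on a projective scheme has finitely many stabilizers, so only finitely many subtori $T_\C\subset\mathbb D$ occur.

For each of them, the smooth invariant subvarieties with a given Hilbert polynomial form a scheme of finite type. It has finitely many connected components. Two points of one component are joined by a piecewise smooth path. Along such a path, the equivariant Ehresmann theorem and Moser's argument identify the corresponding Hamiltonian spaces, up to translation of the moment map. Finally, the identification of $T$ with a given subtorus is unique up to $\mathrm{GL}(\ell^*)$.
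\end{proof}

We close by showing that the statements valid for tall spaces do need to be modified.

\begin{example}\label{exm}
Let $T$ be the maximal torus of $PU(3)$, with positive roots $\eta_1$, $\eta_2$ and $\eta_3=\eta_1+\eta_2$. Let it act on the flag threefold in the usual way, and on $(\PP^1)^3$ with weight $\eta_j$ on the $j$th factor. Give both their normalized monotone structures. By localization and the Weyl denominator formula, both Duistermaat--Heckman measures have Laplace transform
\[
\prod_{j=1}^3\frac{e^{\eta_j}-e^{-\eta_j}}{\eta_j},
\]
up to the same constant. The second Betti numbers are $2$ and $3$. So without tallness the Duistermaat--Heckman function does not even determine the homotopy type.

The flag threefold has three exceptional orbits over the origin, one for each long diagonal of its moment hexagon, so its action does not extend to a toric one. Finally, the circle subgroups of the two-torus acting on $\PP^2$ give infinitely many inequivalent normalized monotone complexity one spaces. So the restriction in the second statement of Theorem \ref{thm:finite} cannot be dropped.
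\end{example}

\begin{thebibliography}{99}

\bibitem{ab} L. Ahlfors and L. Bers, \emph{Riemann's mapping theorem for variable metrics}, Ann. of Math. 72 (1960).

\bibitem{ah} K. Altmann and J. Hausen, \emph{Polyhedral divisors and algebraic torus actions}, Math. Ann. 334 (2006).

\bibitem{bfmn} T. Baier, C. Florentino, J. Mour\~ao and J. Nunes, \emph{Toric K\"ahler metrics seen from infinity, quantization and compact tropical amoebas}, J. Differential Geom. 89 (2011).

\bibitem{ck} I. Charton and L. Kessler, \emph{Monotone symplectic six-manifolds that admit a Hamiltonian GKM action are diffeomorphic to smooth Fano threefolds}, arXiv:2308.10541.

\bibitem{ckt} I. Charton, L. Kessler and S. Tolman, \emph{K\"ahler complexity one Hamiltonian $T$-manifolds have trivial paintings}, arXiv:2603.12404.

\bibitem{css} I. Charton, S. Sabatini and D. Sepe, \emph{Compact monotone tall complexity one $T$-spaces}, arXiv:2307.04198.

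\bibitem{cho} Y. Cho, \emph{Classification of six dimensional monotone symplectic manifolds admitting semifree circle actions}, arXiv:1912.13172.

\bibitem{delzant} T. Delzant, \emph{Hamiltoniens p\'eriodiques et images convexes de l'application moment}, Bull. Soc. Math. France 116 (1988).

\bibitem{dh} J. J. Duistermaat and G. J. Heckman, \emph{On the variation in the cohomology of the symplectic form of the reduced phase space}, Invent. Math. 69 (1982).

\bibitem{es} C. J. Earle and A. Schatz, \emph{Teichm\"uller theory for surfaces with boundary}, J. Differential Geom. 4 (1970).

\bibitem{fp_hyp} J. Fine and D. Panov, \emph{Hyperbolic geometry and non-K\"ahler manifolds with trivial canonical bundle}, Geom. Topol. 14 (2010).

\bibitem{fp} J. Fine and D. Panov, \emph{Circle-invariant fat bundles and symplectic Fano 6-manifolds}, J. London Math. Soc. 91 (2015).

\bibitem{gs-kahler} V. Guillemin and S. Sternberg, \emph{Geometric quantization and multiplicities of group representations}, Invent. Math. 67 (1982).

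\bibitem{gs} V. Guillemin and S. Sternberg, \emph{A normal form for the moment map}, in: Differential geometric methods in mathematical physics, Reidel, 1984.

\bibitem{karshon} Y. Karshon, \emph{Periodic Hamiltonian flows on four dimensional manifolds}, Mem. Amer. Math. Soc. 141 (1999).

\bibitem{kt1} Y. Karshon and S. Tolman, \emph{Centered complexity one Hamiltonian torus actions}, Trans. Amer. Math. Soc. 353 (2001).

\bibitem{kt2} Y. Karshon and S. Tolman, \emph{Complete invariants for Hamiltonian torus actions with two dimensional quotients}, J. Symplectic Geom. 2 (2003).

\bibitem{kt3} Y. Karshon and S. Tolman, \emph{Classification of Hamiltonian torus actions with two-dimensional quotients}, Geom. Topol. 18 (2014).

\bibitem{kmm} J. Koll\'ar, Y. Miyaoka and S. Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. 36 (1992).

\bibitem{ksz} P. Konstantis, S. Sabatini and L. Zoller, \emph{Finiteness and boundedness of positive monotone Hamiltonian GKM$_3$ spaces}, arXiv:2606.28768.

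\bibitem{lw} N. C. Leung and D. Wang, \emph{Geodesic rays in space of K\"ahler metrics with $T$-symmetry}, Adv. Math. (2024).

\bibitem{lp} N. Lindsay and D. Panov, \emph{$S^1$-invariant symplectic hypersurfaces in dimension 6 and the Fano condition}, J. Topol. 12 (2019).

\bibitem{liu} Y. Liu, \emph{Tall complexity one spaces with $k$-colorable skeleton}, arXiv:2607.00441.

\bibitem{lpt} Y. Liu, J. Palmer and S. Tolman, \emph{Extending tall complexity-1 spaces to symplectic toric manifolds}, as quoted in \cite{ckt,liu}.

\bibitem{malgrange} B. Malgrange, \emph{Ideals of differentiable functions}, Oxford University Press, 1966.

\bibitem{marle} C.-M. Marle, \emph{Mod\`ele d'action hamiltonienne d'un groupe de Lie sur une vari\'et\'e symplectique}, Rend. Sem. Mat. Univ. Politec. Torino 43 (1985).

\bibitem{mcduff} D. McDuff, \emph{The structure of rational and ruled symplectic 4-manifolds}, J. Amer. Math. Soc. 3 (1990).

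\bibitem{ss} S. Sabatini and D. Sepe, \emph{On topological properties of positive complexity one spaces}, arXiv:1905.13041.

\bibitem{sjamaar} R. Sjamaar, \emph{Convexity properties of the moment mapping re-examined}, Adv. Math. 138 (1998).

\bibitem{timashev} D. A. Timashev, \emph{Classification of $G$-varieties of complexity 1}, Izv. Math. 61 (1997).

\bibitem{tolman} S. Tolman, \emph{Examples of non-K\"ahler Hamiltonian torus actions}, Invent. Math. 131 (1998).

\bibitem{whitney} H. Whitney, \emph{Differentiable even functions}, Duke Math. J. 10 (1943).

\end{thebibliography}

\end{document}
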